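\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TR}{\operatorname{\mathbf{Tr}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Num}{\mathcal{N}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ad}{\mathsf{a}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Optimal constant for a fourth-order CLR inequality]{The optimal Cwikel--Lieb--Rozenblum constant for the bilaplacian in dimension six via matrix conformal factors}
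\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_0$ be the best constant in the Sobolev inequality $\|u\|_{L^6}\leq K_0\|\Delta u\|_{L^2}$ on $\R^6$. We prove that, for every potential $V\geq 0$, the number of negative eigenvalues of $\Delta^2-V$ is at most
\[ K_0^3\int_{\R^6}V^{3/2}\,dx. \]
The constant is optimal. It is unchanged for matrix-valued potentials, and we find all cases of equality. This determines every conformal eigenvalue of the Paneitz operator on $\Sp^6$: the $N$-th one is $N^{2/3}$ times the first, and it is not attained if $N\geq 2$. A degree argument reduces the problem to positive definite matrix solutions of a Lane--Emden equation. We bound their energy from below by means of a Gauss--Bonnet formula for matrix-valued conformal factors.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Let $k\geq 1$ and $n>2k$ be integers, and write $\Delta=-\operatorname{div}\nabla$. We denote by $D^{k,2}(\R^n)$ the completion of $C_c^\infty(\R^n)$ for the norm $\|\Delta^{k/2}u\|_{L^2}$, and by $K_0=K_0(n,k)$ the best constant in
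\begin{equation}\label{eq:sob}
\|u\|_{L^{\frac{2n}{n-2k}}(\R^n)}^2\leq K_0^2\,\|\Delta^{k/2}u\|_{L^2(\R^n)}^2 .
\end{equation}
Its value and the extremals are known \cite{Lie83,Bec93}. The same constant is admissible on any closed manifold once lower-order terms are added. This is due to Hebey and Vaugon \cite{HebVau96} for $k=1$, to Hebey \cite{Heb03} for $k=2$, and to Carletti \cite{Car24} and Zeitler \cite{Zei24} for all $k$.

By H\"older's inequality, \eqref{eq:sob} says that $\Delta^k-V$, with $V\geq0$, can have a negative eigenvalue only if $\int V^{n/2k}>K_0^{-n/k}$. The Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cwi77,Lie76,Roz72} is the corresponding statement for all eigenvalues: there is $L>0$ such that
\begin{equation}\label{eq:clr}
\#\{\text{negative eigenvalues of }\Delta^k-V\}\leq L\int_{\R^n}V^{\frac{n}{2k}}\,dx .
\end{equation}
Necessarily $L\geq K_0^{n/k}$. We ask whether one can take $L=K_0^{n/k}$, that is, whether $N$ bound states always cost $N$ times as much as a single one. We prove that this is so for $k=2$ and $n=6$, where
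\[ K_0^{-3}=24^{3/2}|\Sp^6|=\tfrac{256}{5}\sqrt6\,\pi^3 . \]

\begin{definition}
A \emph{potential of size $m$} is a function $W\in L^{3/2}(\R^6)$ with values in the real symmetric non-negative $m\times m$ matrices. We let $\Num(W)$ be the largest dimension of a subspace of $D^{2,2}(\R^6;\R^m)$ on which
\[ \int_{\R^6}\big(|\Delta\phi|^2-\phi\cdot W\phi\big)\,dx\leq 0 . \]
The \emph{bubble potentials} are the scalar functions
\[ V_{z,t}(x):=24\Big(\frac{2t}{t^2+|x-z|^2}\Big)^4,\qquad z\in\R^6,\ t>0 . \]
\end{definition}

The number $\Num(W)$ counts zero-energy states as well as negative eigenvalues. The function $u=V_{z,t}^{1/4}$ is an extremal for \eqref{eq:sob} and solves $\Delta^2u=V_{z,t}u$. Our main result is the following.

\begin{theorem}\label{th:main}
For every $m\geq1$ and every potential $W$ of size $m$,
\begin{equation}\label{eq:main}
\Num(W)\leq K_0^3\int_{\R^6}\Tr W^{3/2}\,dx .
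\end{equation}
Equality holds if and only if, in some fixed orthonormal basis of $\R^m$, $W$ is diagonal and each diagonal entry is either zero or a bubble potential. In particular, for $k=2$ and $n=6$ the best constant in \eqref{eq:clr} is $K_0^3=5/(256\sqrt6\,\pi^3)$.
\end{theorem}

To our knowledge, the best constant in \eqref{eq:clr} was not known for any $k\geq2$ in any dimension. Non-optimal upper bounds are in \cite{HKRV23,CorRie24}. For $k=1$, the value of $L$ is the endpoint case of the Lieb--Thirring conjecture \cite{LieThi76}. Glaser, Grosse and Martin \cite{GGM78} obtained the Sobolev constant for radial potentials when $n=4$, and showed that it is not admissible when $n\geq7$. Optimizers for a bounded number of eigenvalues are studied in \cite{FGL21,LiZen26}. In dimension one, and for positive moments of the eigenvalues, the conjecture was recently settled in \cite{ReaSch26,OAI26}, including for matrix potentials. A restriction on the dimension is needed in Theorem \ref{th:main}: the analogous statement for $\Delta^2$ is false for all $n\geq8$ (Remark \ref{rem:dim}). We do not settle the cases $n=5$ and $n=7$, nor any case with $k\geq3$.

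Theorem \ref{th:main} has a geometric form. Let $\lambda_N(h)$ be the $N$-th eigenvalue of the Paneitz operator of a metric $h$ conformal to the round metric $g_0$ of $\Sp^6$. The $N$-th \emph{conformal eigenvalue} is
\[ \Lambda_N(\Sp^6):=\inf_{h\in[g_0]}\lambda_N(h)\operatorname{Vol}(\Sp^6,h)^{2/3}. \]
Such invariants were introduced by Ammann and Humbert \cite{AmmHum06} for the conformal Laplacian. Humbert, Petrides and Premoselli \cite{HPP25} studied them for all GJMS operators, allowing generalized metrics, which here are the metrics $V^{1/2}g_0$ with $0\leq V\in L^{3/2}\setminus\{0\}$. They computed the second conformal eigenvalue of the sphere and showed that it is not attained. They left open the problem of deciding which conformal eigenvalues of the sphere are attained. We solve it for the Paneitz operator of $\Sp^6$.

\begin{corollary}\label{cor:conf}
For all $N\geq1$ we have $\Lambda_N(\Sp^6)=N^{2/3}K_0^{-2}$. If $N\geq2$, the infimum is not attained, even by a generalized metric.
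\end{corollary}

Let us outline the proof of Theorem \ref{th:main}. The difficulty is that excited states change sign, so that the usual proofs of \eqref{eq:sob} do not apply to them. We trade excited states for internal degrees of freedom. From any $N$ bound states we build a potential of size $N$, with no larger norm, whose \emph{ground state} has multiplicity at least $N$. This step uses a degree argument and the fact that the Green's function is a multiple of $|x-y|^{-2}$. Applied twice to a minimizer of a subcritical problem, it produces a positive definite $N\times N$ matrix function $U$ solving
\[ PU=U^{q-1}\qquad\text{on }\Sp^6, \]
where $P$ is the Paneitz operator of $g_0$. We then conclude with the following sharp inequality, in which the matrices need not commute.

\begin{theorem}\label{th:matrix}
Let $U$ be a smooth function on $\Sp^6$ with values in the positive definite symmetric $N\times N$ matrices, and assume that $PU\geq0$. Then
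\begin{equation}\label{eq:matrix}
\int_{\Sp^6}\Tr\big(U^{-1/2}(PU)\,U^{-1/2}\big)^{3/2}dv\geq N K_0^{-3}.
\end{equation}
If equality holds, then $U=C^T\diag(u_1,\dots,u_N)\,C$, where $C$ is a constant invertible matrix and each metric $u_i^2g_0$ has constant sectional curvature.
\end{theorem}

For $N=1$, \eqref{eq:matrix} bounds the $L^{3/2}$ norm of the $Q$-curvature of $U^2g_0$ from below, and follows from \eqref{eq:sob}. For $N\geq2$, we attach to $U$ a matrix-valued Schouten tensor and a second tensor which measures non-commutativity. The assumption $PU\geq0$ confines this pair to a convex cone. On that cone a Gauss--Bonnet formula and three integrations by parts bound the deficit in \eqref{eq:matrix} from below by a sum of non-negative terms.

Several ingredients have precedents. Matrix-valued functions built from eigenfunctions are central to the one-dimensional arguments of \cite{BenLos00,ReaSch26,OAI26}, and a linear recombination of eigenfunctions is selected by a topological argument in \cite{OAI26}. Testing with the coordinate functions of the sphere is the device of Frank and Lieb \cite{FraLie12}. The block matrix in Proposition \ref{prop:struct} comes from the circle of ideas around the inequality of Araki and Yamagami \cite{AraYam81}. For scalar conformal factors, the Gauss--Bonnet formula was used to estimate the Yamabe constant in dimensions four and six by Gursky \cite{Gur94}.

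The paper is organized as follows. Section \ref{sec:prelim} transfers the problem to the sphere and proves a property of ground states. Section \ref{sec:red} contains the reduction to a matrix equation. Theorem \ref{th:matrix} is proved in Section \ref{sec:curv}, and Theorem \ref{th:main} and Corollary \ref{cor:conf} in Section \ref{sec:opt}. The algebraic computations are carried out in the appendix.

\section{Preliminary results}\label{sec:prelim}

\subsection{Potentials on the sphere}
We write $\xi=(\xi_0,\dots,\xi_6)$ for points of $\Sp^6$. The Paneitz operator of the round metric is $P=\Delta^2+10\Delta+24$. We use the following standard facts, see \cite{Bec93,Lie83}. Let $\xi(x)$ be the inverse stereographic projection and $\Omega(x)=2/(1+|x|^2)$. Then
\begin{equation}\label{eq:stereo}
\Delta^2\big(\Omega\,\phi\circ\xi\big)=\Omega^5\,(P\phi)\circ\xi ,
\end{equation}
and $\phi\mapsto\Omega\,\phi\circ\xi$ is an isometry from $H^2(\Sp^6)$, with the norm $\|\phi\|_P^2:=\ip{\phi}{P\phi}$, onto $D^{2,2}(\R^6)$. The inverse $G=P^{-1}$ has kernel $c_0|\xi-\eta|^{-2}$, where $c_0|x-y|^{-2}$ is the Green's function of $\Delta^2$ in $\R^6$.

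A potential $W$ on $\Sp^6$ corresponds to $\Omega^4\,W\circ\xi$ on $\R^6$, and this preserves $\int\Tr W^{3/2}$. In this section and the next we work on $\Sp^6$. Let
\[ \kappa_1(W)\geq\kappa_2(W)\geq\dots\geq0 \]
be the eigenvalues of the compact operator $G^{1/2}WG^{1/2}$ on $L^2(\Sp^6;\R^m)$. The non-zero ones are also those of $W^{1/2}GW^{1/2}$. By Sobolev's inequality they depend continuously on $W\in L^{3/2}$, and by the min-max principle
\[ \Num(W)\geq N\iff\kappa_N(W)\geq1 . \]

\subsection{Ground states with zero mean}
For $0\leq\epsilon<24$ we let $P_\epsilon\phi:=P\phi-\epsilon\bar\phi$, where $\bar\phi$ is the mean value of $\phi$. The inverse $G_\epsilon$ has kernel $c_0|\xi-\eta|^{-2}+c(\epsilon)$, with $c(0)=0$ and $c(\epsilon)>0$ for $\epsilon>0$.

\begin{lemma}\label{lem:mean}
Let $W$ be a potential such that $T:=W^{1/2}G_\epsilon W^{1/2}\leq1$, and let
\[ \mathcal Z:=\Big\{f\in L^2 :\ Tf=f,\ \int_{\Sp^6}W^{1/2}f\,dv=0\Big\}. \]
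Then $T(\xi_af)=\xi_af$ for all $f\in\mathcal Z$ and $a=0,\dots,6$. If $\epsilon>0$, then $\mathcal Z=\{0\}$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal Z$ and $h:=W^{1/2}f\in L^{6/5}$. Since $\xi\cdot\eta\,|\xi-\eta|^{-2}=|\xi-\eta|^{-2}-\frac12$ and $\int h=0$, we have
\[ \sum_a\ip{\xi_af}{T(\xi_af)}=\ip{h}{Gh}+c(\epsilon)\sum_a\Big|\int\xi_ah\Big|^2=\|f\|_{L^2}^2+c(\epsilon)\sum_a\Big|\int\xi_ah\Big|^2 . \]
As $T\leq1$, the left-hand side is at most $\sum_a\|\xi_af\|_{L^2}^2=\|f\|_{L^2}^2$. Hence $T(\xi_af)=\xi_af$ for each $a$. If $\epsilon>0$ we also get $\int\xi_ah=0$, so $\mathcal Z$ is stable under multiplication by polynomials. Then $h$ is orthogonal to all polynomials, so $h=0$ and $f=Tf=0$.
\end{proof}

\section{Reduction to a matrix equation}\label{sec:red}

In this section we fix $N\geq1$ and $r\geq3/2$, and let $q:=2r/(r-1)\in(2,6]$. We call a potential $W\in L^r$ \emph{admissible} if $\kappa_N(W)\geq1$. A \emph{minimizer} is an admissible potential of size $N$ which minimizes $\int\Tr W^r$ among all such potentials.

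\subsection{Construction of a degenerate ground state}

\begin{proposition}\label{prop:degree}
Let $u\in L^q(\Sp^6;\R^{m\times N})$ have columns which are linearly independent as elements of $L^q$. There is a constant $N\times N$ matrix $C$ such that, with $v:=uC$, the potential $W':=(v^Tv)^{(q-2)/2}$ satisfies
\[ \kappa_1(W')=\kappa_N(W')=1 . \]
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the compact convex set of symmetric $N\times N$ matrices $C\geq0$ with $\Tr C=1$. For $C\in\mathcal C$ set $W_C:=(Cu^TuC)^{(q-2)/2}$. This potential is not zero, it depends continuously on $C$ in $L^r$, and $W_Ce=0$ whenever $Ce=0$.

Fix $0<\epsilon<24$. Let $\hat W_C$ be the multiple of $W_C$ for which the largest eigenvalue of $\hat W_C^{1/2}G_\epsilon\hat W_C^{1/2}$ is $1$. The quadratic form
\[ \mathcal Q_C(\phi):=\ip{\phi}{P_\epsilon\phi}-\int\phi\cdot\hat W_C\phi,\qquad\phi\in H^2(\Sp^6;\R^N), \]
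is non-negative and has a non-trivial kernel. Suppose that $\phi$ is in the kernel and $\bar\phi=0$. Then $P_\epsilon\phi=\hat W_C\phi$ and $\int\hat W_C\phi=0$, so Lemma \ref{lem:mean} gives $\hat W_C^{1/2}\phi=0$, and hence $\phi=0$. Thus $\mathcal Q_C$ is positive definite on functions of mean zero. It is a compact perturbation of $\|\cdot\|_P^2$, so it is coercive there. Consequently
\[ e\cdot M(C)e:=\min_{\bar\psi=0}\mathcal Q_C(e+\psi),\qquad e\in\R^N, \]
defines a symmetric matrix $M(C)\geq0$ which is continuous in $C$. The map $\phi\mapsto\bar\phi$ is an isomorphism from $\ker\mathcal Q_C$ onto $\ker M(C)$. In particular $M(C)$ is singular.

Let $M'(C):=(24-\epsilon)|\Sp^6|\,\Id-M(C)$. Taking $\psi=0$ shows that $M'(C)\geq\int\hat W_C$, so $M'(C)$ is non-negative and not zero. If $Ce=0$, then
\[ \mathcal Q_C(e+\psi)=(24-\epsilon)|\Sp^6||e|^2+\mathcal Q_C(\psi)\qquad\text{whenever }\bar\psi=0, \]
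and so $M'(C)e=0$. We have obtained a continuous map
\[ \sigma:\mathcal C\to\mathcal C,\qquad\sigma(C):=M'(C)/\Tr M'(C), \]
with $\ker C\subset\ker\sigma(C)$. The relative boundary of $\mathcal C$ consists of its singular elements, so the homotopy $(1-t)C+t\sigma(C)$ maps this boundary to itself. By Brouwer's degree, $\sigma(C_\epsilon)=\Id/N$ for some $C_\epsilon\in\mathcal C$ (this is trivial if $N=1$). The matrix $M(C_\epsilon)$ is then both scalar and singular, so it vanishes. Therefore the largest eigenvalue of $G_\epsilon^{1/2}W_{C_\epsilon}G_\epsilon^{1/2}$ has multiplicity $N$.

Let $\epsilon\to0$ along a sequence for which $C_\epsilon\to C\in\mathcal C$. By continuity of the eigenvalues, $\kappa_1(W_C)=\kappa_N(W_C)>0$. It remains to multiply $C$ by a positive constant.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $W$ be an admissible potential of size $m$. There is $v\in H^2(\Sp^6;\R^{m\times N})$ such that $W':=(v^Tv)^{(q-2)/2}$ satisfies $\kappa_1(W')=\kappa_N(W')=1$ and
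\begin{equation}\label{eq:dual}
\int\Tr(W')^r\leq\int\Tr W^r .
\end{equation}
If equality holds in \eqref{eq:dual}, then $W=(vv^T)^{(q-2)/2}$ and $Pv=vW'=Wv$.
\end{lemma}

\begin{proof}
Let the columns of $u$ be a basis of an $N$-dimensional space on which $\|\phi\|_P^2\leq\int\phi\cdot W\phi$, and let $v=uC$ be given by Proposition \ref{prop:degree}. Set
\[ I:=\int\Tr(W')^r=\int\Tr(vv^T)^{q/2}=\int\Tr(vW'v^T). \]
We apply $\kappa_1(W')=1$ to the rows of $v$, the defining property of $u$ to the columns of $v$, and then Young's inequality for traces:
\[ I\leq\|v\|_P^2\leq\int\Tr(Wvv^T)\leq\frac1r\int\Tr W^r+\frac2q\,I . \]
Since $\frac1r+\frac2q=1$, this is \eqref{eq:dual}. Equality in Young's inequality forces $W=(vv^T)^{(q-2)/2}$, by strict convexity of $W\mapsto\Tr W^r$, and then $Wv=vW'$. Equality in the first step means that the rows of $v$ lie in the kernel of the non-negative operator $P-W'$.
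\end{proof}

\subsection{Structure of minimizers}

\begin{proposition}\label{prop:struct}
Let $W$ be a minimizer with $\kappa_1(W)=1$. Then $W=U^{q-2}$, where $U$ is smooth, symmetric and positive definite, and $PU=U^{q-1}$. Moreover, the kernel of $P-W$ is spanned by the columns of $U$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A symmetric solution.} Since $W$ is a minimizer, equality holds in Lemma \ref{lem:dual}. Set
\[ \mathcal V:=\begin{pmatrix}0&v\\v^T&0\end{pmatrix},\qquad\mathcal W:=|\mathcal V|^{q-2}=\begin{pmatrix}W&0\\0&W'\end{pmatrix},\qquad h_\pm:=\mathcal V_\pm^{\,q-1}, \]
where $\mathcal V_\pm\geq0$ are the positive and negative parts of the symmetric matrix $\mathcal V$. Then $P\mathcal V=h_+-h_-$, $h_++h_-=\mathcal W|\mathcal V|$ and $\kappa_1(\mathcal W)=1$. Applying $\mathcal W^{1/2}G\mathcal W^{1/2}\leq1$ to the columns of $\mathcal W^{1/2}|\mathcal V|$, we find
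\[ \ip{h_++h_-}{G(h_++h_-)}\leq\int\Tr|\mathcal V|^q=\ip{h_+-h_-}{G(h_+-h_-)} . \]
This means that
\[ \iint|\xi-\eta|^{-2}\Tr\big(h_+(\xi)h_-(\eta)\big)\,dv(\xi)\,dv(\eta)\leq0 . \]
As $h_\pm\geq0$, it follows that $h_+(\xi)h_-(\eta)=0$ for almost all $(\xi,\eta)$. The matrices $Gh_+$ and $Gh_-$ are therefore non-negative, with product zero and difference $\mathcal V$. So they equal $\mathcal V_+$ and $\mathcal V_-$, and $|\mathcal V|=G(|\mathcal V|^{q-1})$. The upper left block $U:=(vv^T)^{1/2}$ of $|\mathcal V|$ satisfies
\begin{equation}\label{eq:U}
U=G(U^{q-1}),\qquad W=U^{q-2}.
\end{equation}

\textbf{Step 2: $U$ is positive definite.} Let $\mathcal E\subset\R^N$ be the range of $\int U^{q-1}$. Then $U$ vanishes on $\mathcal E^\perp$. Since $U\geq\frac{c_0}4\int U^{q-1}$ by \eqref{eq:U}, $U$ is uniformly positive on $\mathcal E$. Every $\phi\in\ker(P-W)$ satisfies $\phi=G(W\phi)$, and so takes values in $\mathcal E$.

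We claim that $\phi\mapsto\bar\phi$ is injective on $\ker(P-W)$. If $\bar\phi=0$, then $\int W\phi=0$, and Lemma \ref{lem:mean} with $\epsilon=0$ gives $W^{1/2}G(\xi_aW\phi)=W^{1/2}\xi_a\phi$. Since $W$ is invertible on $\mathcal E$, we get $P(\xi_a\phi)=\xi_aP\phi$, and hence $\sum_a\|\xi_a\phi\|_P^2=\|\phi\|_P^2$. On the other hand $\sum_a\xi_a\Delta(\xi_a\phi)=(\Delta+6)\phi$, so by the Cauchy--Schwarz inequality
\[ \sum_a\|\xi_a\phi\|_P^2\geq\|(\Delta+6)\phi\|_{L^2}^2+10\ip{\phi}{(\Delta+6)\phi}+24\|\phi\|_{L^2}^2\geq\|\phi\|_P^2+96\|\phi\|_{L^2}^2 . \]
Thus $\phi=0$, as claimed. It follows that $N\leq\dim\ker(P-W)\leq\dim\mathcal E$. Hence $\mathcal E=\R^N$, and the $N$ columns of $U$ span the kernel.

\textbf{Step 3: Regularity.} Given $6<t<\infty$, write $W=W_1+W_2$ with $W_2$ bounded and $W_1$ small in $L^{3/2}$. By the Hardy--Littlewood--Sobolev inequality, $\phi\mapsto G(W_1\phi)$ is a contraction of both $L^6$ and $L^t$. Since $U-G(W_1U)=G(W_2U)$ is bounded, $U\in L^t$. Hence $U\in C^3$ by \eqref{eq:U}. The map $U\mapsto U^{q-1}$ is smooth on positive definite matrices, so $U$ is smooth by elliptic regularity.
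\end{proof}

\section{Curvature of a matrix conformal factor}\label{sec:curv}

Let $U$ be as in Theorem \ref{th:matrix}. In this section we work on $\R^6$ and keep the letter $U$ for $\Omega\,U\circ\xi$. Then $\Delta^2U\geq0$, and near infinity
\begin{equation}\label{eq:kelvin}
U(x)=|x|^{-2}\tilde U(x/|x|^2),
\end{equation}
with $\tilde U$ smooth and positive definite near $0$. Set
\[ S:=U^{1/2},\qquad Q:=S^{-1}(\Delta^2U)S^{-1}\geq0 . \]
By \eqref{eq:stereo}, the left-hand side of \eqref{eq:matrix} is $\int_{\R^6}\Tr Q^{3/2}dx$.

Greek indices run from $1$ to $6$ and are summed when repeated. For $N\times N$ matrices we write $X\circ X':=\frac12(XX'+X'X)$ and $\ip{X}{X'}:=\Tr(X^TX')$. Inner products and norms of tensors include the sum over all indices.

\subsection{The Schouten tensor and its positivity}
Decompose
\[ S\,\partial_\mu(S^{-1})=\tfrac12p_\mu+\omega_\mu , \]
with $p_\mu$ symmetric and $\omega_\mu$ antisymmetric, and define
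\[ D_\mu X:=\partial_\mu X+[\omega_\mu,X],\qquad\pp_\mu X:=p_\mu\circ X,\qquad p^2:=p_\mu p_\mu . \]
The operators $\pp_\mu$ and $[p_\mu,\cdot\,]$ are symmetric for $\ip{\cdot}{\cdot}$. By the product rule,
\begin{equation}\label{eq:prod}
\begin{aligned}
\partial_\mu(SXS)&=S\,(D_\mu X-\pp_\mu X)\,S,\\
\partial_\mu(S^{-1}XS^{-1})&=S^{-1}(D_\mu X+\pp_\mu X)\,S^{-1}.
\end{aligned}
\end{equation}
The connection form $S\,d(S^{-1})$ is flat. The symmetric and antisymmetric parts of this statement are
\begin{equation}\label{eq:flat}
D_\mu p_\nu=D_\nu p_\mu,\qquad\partial_\mu\omega_\nu-\partial_\nu\omega_\mu+[\omega_\mu,\omega_\nu]=-\tfrac14[p_\mu,p_\nu].
\end{equation}

\begin{definition}
We introduce the tensors
\begin{gather*}
A_{\mu\nu}:=D_\mu p_\nu+p_\mu\circ p_\nu-\tfrac12p^2\delta_{\mu\nu},\qquad F_{\mu\nu}:=[p_\mu,p_\nu],\\
J:=A_{\mu\mu},\qquad E_{\mu\nu}:=A_{\mu\nu}-\tfrac16J\delta_{\mu\nu},
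\end{gather*}
to which we assign the weight $2$, and the tensors of weight $3$
\[ Y_\nu:=[p_\alpha,F_{\alpha\nu}],\qquad B_\nu:=[p_\alpha,A_{\alpha\nu}],\qquad Z_\nu:=[p_\nu,J]. \]
If $X_{\mu_1\dots\mu_l}$ has weight $w$, its covariant derivative is the tensor of weight $w+1$
\begin{multline}\label{eq:nabla}
\nabla_\rho X_{\mu_1\dots\mu_l}:=(D_\rho+w\,\pp_\rho)X_{\mu_1\dots\mu_l}\\
+\sum_{i=1}^l\big(\pp_{\mu_i}X_{\mu_1\dots\rho\dots\mu_l}-\delta_{\rho\mu_i}\pp_\alpha X_{\mu_1\dots\alpha\dots\mu_l}\big),
\end{multline}
where $\rho$ and $\alpha$ replace the $i$-th index.
\end{definition}

When $N=1$, $A$ and $\nabla$ are the Schouten tensor and the Levi-Civita connection of the metric $U^2dx^2$, and $F,Y,B,Z$ vanish. In general, $\nabla$ commutes with contraction of indices. By \eqref{eq:prod},
\begin{equation}\label{eq:hess}
S\,\partial_\mu(U^{-1})\,S=p_\mu,\qquad S\,\partial_\mu\partial_\nu(U^{-1})\,S=A_{\mu\nu}+\tfrac12p^2\delta_{\mu\nu}.
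\end{equation}

We regard $A$, $E$ and $F$ as block matrices acting on $\R^6\otimes\R^N$. All three are then \emph{symmetric}, since $F_{\mu\nu}^T=F_{\nu\mu}$. We write $\TR$ for the trace on this space, where $J$ acts as $\Id\otimes J$, and we keep $\Tr$ for the trace on $\R^N$. For instance $\TR(E^2F)=\Tr(E_{\mu\nu}E_{\nu\rho}F_{\rho\mu})$. Because $E_{\mu\nu}F_{\nu\mu}=0$, we have
\begin{equation}\label{eq:JEF}
\begin{gathered}
\TR(JEF)=\TR(JFE)=0,\\
\TR(A^2F)=\TR(E^2F),\qquad\TR(AF^2)=\TR\big(EF^2+\tfrac16JF^2\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:cone}
At every point, $J\geq0$ and $\Sigma:=\frac13J-E-F\geq0$.
\end{lemma}

\begin{proof}
We have $U(x)=c_0\int|x-y|^{-2}\Delta^2U(y)\,dy$, and we may differentiate twice under the integral sign. Fix $x$, and let
\[ \zeta:=\frac{x-y}{|x-y|^2},\qquad dm(y):=\frac{c_0}{|x-y|^2}\,S(x)^{-1}\Delta^2U(y)\,S(x)^{-1}dy . \]
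Then $dm$ is a non-negative matrix-valued measure of total mass $\Id$. By \eqref{eq:prod},
\[ \int2\zeta_\mu\,dm=p_\mu,\qquad\int\big(8\zeta_\mu\zeta_\nu-2|\zeta|^2\delta_{\mu\nu}\big)\,dm=-A_{\mu\nu}+2p_\mu\circ p_\nu-\tfrac12p^2\delta_{\mu\nu}. \]
The block matrix
\[ \Sigma'_{\mu\nu}:=2\int(2\zeta_\mu-p_\mu)\,dm\,(2\zeta_\nu-p_\nu)=8\int\zeta_\mu\zeta_\nu\,dm-2p_\mu p_\nu \]
is non-negative, and the previous identity reads $\Sigma'_{\mu\nu}-\frac14\Sigma'_{\alpha\alpha}\delta_{\mu\nu}=-A_{\mu\nu}-F_{\mu\nu}$. Contracting gives $\Sigma'_{\alpha\alpha}=2J$. Hence $J\geq0$ and $\Sigma'=\frac12J-A-F=\Sigma$.
\end{proof}

\subsection{Integral identities}
The next lemma is proved in Appendix \ref{app:diff}.

\begin{lemma}\label{lem:diff}
The tensor $\nabla_\rho A_{\mu\nu}+\frac14\delta_{\mu\nu}Y_\rho$ is symmetric in its three indices, and
\begin{align}
\nabla_\mu A_{\mu\nu}&=\nabla_\nu J+\tfrac54Y_\nu,\label{eq:divA}\\
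\nabla_\rho F_{\mu\nu}&=[p_\mu,A_{\nu\rho}]-[p_\nu,A_{\mu\rho}].\label{eq:dF}
\end{align}
For every tensor $X_{\alpha\nu}$ of weight $2$, giving the weight $3$ to $[p_\alpha,X_{\alpha\nu}]$,
\begin{multline}\label{eq:comm}
\nabla_\rho[p_\alpha,X_{\alpha\nu}]=[p_\alpha,\nabla_\rho X_{\alpha\nu}]+[A_{\rho\alpha},X_{\alpha\nu}]\\
+3F_{\rho\alpha}\circ X_{\alpha\nu}+F_{\nu\alpha}\circ X_{\alpha\rho}+\delta_{\rho\nu}F_{\alpha\beta}\circ X_{\alpha\beta}.
\end{multline}
Finally,
\begin{equation}\label{eq:Q}
Q=-\nabla_\mu(\nabla_\mu J+Y_\mu)+3J^2-2A_{\mu\nu}A_{\nu\mu}-3F_{\mu\nu}F_{\nu\mu}+\tfrac94[p_\mu,Z_\mu].
\end{equation}
\end{lemma}

By \eqref{eq:kelvin}, as $|x|\to\infty$,
\begin{equation}\label{eq:asym}
p_\mu=2x_\mu|x|^{-2}\,\Id+O(|x|^{-2}),\qquad\omega_\mu=O(|x|^{-2}),
\end{equation}
and each derivative of the remainders gains a factor $|x|^{-1}$. The leading term contributes nothing to $A$ or $F$. Hence $A$ and $F$ are $O(|x|^{-3})$, and $\nabla A$, $\nabla F$, $Y$, $B$, $Z$ are $O(|x|^{-4})$. All the integrals below are over $\R^6$ and converge absolutely.

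\begin{proposition}\label{prop:int}
We have
\begin{align}
\int\Tr(JQ)&=\int|\nabla J|^2+\ip{\nabla J}{Y}+\tfrac94|Z|^2+\tfrac83\Tr J^3-\TR(2JE^2+3JF^2),\label{eq:I1}\\
0&=\int\ip{\nabla J}{Y}+\tfrac54|Y|^2+\tfrac12|\nabla F|^2+\TR\big(2E^2F+4EF^2-\tfrac13JF^2\big),\label{eq:I2}\\
0&=\int\ip{B-Z}{B}+\tfrac14|Y|^2+\TR\big(2E^2F+2EF^2+\tfrac13JF^2\big).\label{eq:I3}
\end{align}
\end{proposition}

\begin{proof}
Let $X_I$ and $X'_{\rho I}$ have weights $w$ and $w'$, where $I$ is a multi-index. In
\[ \ip{\nabla_\rho X_I}{X'_{\rho I}}+\ip{X_I}{\nabla_\rho X'_{\rho I}} \]
the terms of \eqref{eq:nabla} coming from the indices in $I$ cancel in pairs. What remains is $\partial_\rho\ip{X_I}{X'_{\rho I}}+(w+w'-5)\ip{\pp_\rho X_I}{X'_{\rho I}}$. So we may integrate by parts when $w+w'=5$. In the three cases below $\ip{X_I}{X'_{\rho I}}=O(|x|^{-7})$, and there is no boundary term.

Taking $X=J$ and $X'=\nabla J+Y$, we obtain \eqref{eq:I1} from \eqref{eq:Q}.

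Take now $X=Y$ and $X'=A$. By \eqref{eq:divA}, $\ip{Y_\nu}{\nabla_\rho A_{\rho\nu}}=\ip{\nabla J}{Y}+\frac54|Y|^2$. By \eqref{eq:dF}, $\ip{[p_\alpha,A_{\rho\nu}]}{\nabla_\rho F_{\alpha\nu}}=\frac12|\nabla F|^2$. Therefore \eqref{eq:comm}, applied to $F$, gives
\[ \ip{\nabla_\rho Y_\nu}{A_{\rho\nu}}=\tfrac12|\nabla F|^2+\TR(2A^2F+4AF^2-JF^2). \]
With \eqref{eq:JEF}, this proves \eqref{eq:I2}.

Finally take $X=B$ and $X'=F$. By \eqref{eq:dF}, $\nabla_\rho F_{\rho\nu}=B_\nu-Z_\nu$. By the symmetry stated in Lemma \ref{lem:diff},
\[ \ip{[p_\alpha,\nabla_\rho A_{\alpha\nu}]}{F_{\rho\nu}}=-\tfrac14\ip{[p_\nu,Y_\rho]}{F_{\rho\nu}}=\tfrac14|Y|^2 . \]
Therefore \eqref{eq:comm}, applied to $A$, gives $\ip{\nabla_\rho B_\nu}{F_{\rho\nu}}=\frac14|Y|^2+\TR(2A^2F+2AF^2)$, and \eqref{eq:I3} follows.
\end{proof}

\subsection{A Gauss--Bonnet formula}

\begin{proposition}\label{prop:GB}
Let
\[ \mathcal G:=\Tr J^3+\TR\Big(-\tfrac{18}5JE^2-\tfrac9{10}JF^2+\tfrac{18}5E^3+\tfrac{54}5E^2F+\tfrac{54}5EF^2+\tfrac95F^3\Big). \]
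Then $\int_{\R^6}\mathcal G\,dx=27N|\Sp^6|$.
\end{proposition}

\begin{proof}
Consider the Clifford algebra with generators $\gamma_\mu$ and relations $\gamma_\mu\circ\gamma_\nu=\delta_{\mu\nu}$. We write $\gamma_{\mu\nu}$ and $\gamma_{\mu\nu\alpha\beta}$ for the products of the corresponding generators when the indices are distinct, and for $0$ otherwise. Let $\tau$ denote the coefficient of $\gamma_1\cdots\gamma_6$. It is a trace on the even subalgebra. We introduce the connection form
\[ \mathcal A:=\big(1\otimes\omega_\mu-\tfrac12\gamma_{\mu\alpha}\otimes p_\alpha\big)\,dx^\mu . \]
To compute $\mathcal F:=d\mathcal A+\mathcal A\wedge\mathcal A$, we use \eqref{eq:flat}, the rule
\[ [a\otimes X,b\otimes X']=[a,b]\otimes(X\circ X')+(a\circ b)\otimes[X,X'], \]
and the identities
\begin{align*}
\tfrac12[\gamma_{\mu\alpha},\gamma_{\nu\beta}]&=\delta_{\alpha\nu}\gamma_{\mu\beta}-\delta_{\alpha\beta}\gamma_{\mu\nu}-\delta_{\mu\nu}\gamma_{\alpha\beta}+\delta_{\mu\beta}\gamma_{\alpha\nu},\\
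\gamma_{\mu\alpha}\circ\gamma_{\nu\beta}&=-\gamma_{\mu\nu\alpha\beta}+\delta_{\mu\beta}\delta_{\alpha\nu}-\delta_{\mu\nu}\delta_{\alpha\beta}.
\end{align*}
We obtain
\begin{equation}\label{eq:curv}
2\mathcal F=\big(\gamma_{\mu\alpha}\otimes A_{\nu\alpha}-\tfrac12\,1\otimes F_{\mu\nu}-\tfrac14\gamma_{\mu\nu\alpha\beta}\otimes F_{\alpha\beta}\big)\,dx^\mu\wedge dx^\nu .
\end{equation}
By Lemma \ref{lem:cliff} below, $(\tau\otimes\Tr)(2\mathcal F)^3=\frac{10}3\mathcal G\,dx$. On the other hand, the Chern--Simons formula \cite{CheSim74}, which only uses that $\tau\otimes\Tr$ is a trace, gives
\[ (\tau\otimes\Tr)\mathcal F^3=d\,(\tau\otimes\Tr)\big(\mathcal A(d\mathcal A)^2+\tfrac32\mathcal A^3d\mathcal A+\tfrac35\mathcal A^5\big). \]
By \eqref{eq:asym}, the $5$-form on the right is independent of $U$ up to $O(|x|^{-6})$. By Stokes' theorem, $\int\mathcal G\,dx$ is thus independent of $U$. For $U=\Omega\,\Id$ we have $E=F=0$ and $J=3\Omega^2\,\Id$, which gives the stated value.
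\end{proof}

\subsection{Proof of Theorem \ref{th:matrix}}
Since $Q\geq0$ and $J\geq0$, Young's inequality for traces gives
\[ \Tr\big(\tfrac38Q\big)^{3/2}\geq\tfrac9{16}\Tr(JQ)-\tfrac12\Tr J^3 . \]
We integrate, use \eqref{eq:I1}, and subtract the identity of Proposition \ref{prop:GB}. We then add $\frac9{10}$ times \eqref{eq:I2} and $\frac{81}{16}$ times \eqref{eq:I3}. The terms in $\Tr J^3$ cancel, and we obtain
\begin{equation}\label{eq:deficit}
\int\Tr\big(\tfrac38Q\big)^{3/2}-27N|\Sp^6|\geq\int(\mathcal R_2+\mathcal R_3),
\end{equation}
where
\begin{align*}
\mathcal R_2&=\tfrac9{16}|\nabla J|^2+\tfrac{117}{80}\ip{\nabla J}{Y}+\tfrac{153}{64}|Y|^2+\tfrac9{20}|\nabla F|^2+\tfrac{81}{64}|Z|^2+\tfrac{81}{16}\ip{B-Z}{B},\\
\mathcal R_3&=\TR\Big(\tfrac{99}{40}JE^2+\tfrac35JF^2-\tfrac{18}5E^3+\tfrac98E^2F+\tfrac{117}{40}EF^2-\tfrac95F^3\Big).
\end{align*}
Expanding the squares, and using \eqref{eq:JEF} and $\Sigma=\frac13J-E-F$, one checks that
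\begin{align*}
\mathcal R_2&=\tfrac9{16}\big|\nabla J+\tfrac{13}{10}Y\big|^2+\tfrac{36}{25}|Y|^2+\tfrac9{20}|\nabla F|^2+\tfrac{81}{64}|2B-Z|^2,\\
\mathcal R_3&=\tfrac{51}{40}\TR(JE^2)+\tfrac95\TR\Big(\Sigma\Big[\big(F-\tfrac{21}{16}E\big)^2+\tfrac{71}{256}E^2\Big]\Big).
\end{align*}
By Lemma \ref{lem:cone}, and since $E$ and $F$ are symmetric block matrices, every term is non-negative. As $27\,(8/3)^{3/2}=24^{3/2}$, \eqref{eq:deficit} proves \eqref{eq:matrix}.

Assume that equality holds. Then $Y=0$, $2B=Z$ and $JE=0$. Since $\ip{p_\nu}{Y_\nu}=|F|^2$, we get $F=0$, and so $E\leq\frac13J$. As $J$ vanishes on the range of $E$, this gives $E\leq0$, and $\TR E=0$ forces $E=0$. Then $B=\frac16Z$, so $Z=0$.

By \eqref{eq:hess}, the Hessian of each entry of $U^{-1}$ is now a multiple of $\delta_{\mu\nu}$. Hence $U^{-1}=H+x_\mu H_\mu+|x|^2H'$ with constant symmetric coefficients. At $x=0$ we have
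\[ SHS=\Id,\qquad SH_\mu S=p_\mu,\qquad12\,SH'S=J+3p^2, \]
and these matrices commute because $F=0$ and $Z=0$. So $S(0)U^{-1}S(0)$ is diagonal in a fixed orthonormal basis. Its diagonal entries are positive and grow like $|x|^2$, hence have the form $c\,(t^2+|x-z|^2)$ with $c,t>0$. This is the announced form of $U$. \qed

\section{The optimal constant for the CLR inequality}\label{sec:opt}

\subsection{Proof of Theorem \ref{th:main}}
We work on $\Sp^6$. Let $N:=\Num(W)$. We may assume $N\geq1$, the case $N=0$ being trivial.

Let first $\tilde W$ be any bounded potential with $\kappa_N(\tilde W)\geq1$, and fix $r>3/2$. By Lemma \ref{lem:dual}, the infimum of $\int\Tr(\cdot)^r$ over admissible potentials of size $N$ is at most $\int\Tr\tilde W^r$. This infimum is attained. Indeed, a minimizing sequence $W_j$ has a weakly convergent subsequence in $L^r$. Since $q<6$, the embedding $H^2\subset L^q$ is compact, so $G^{1/2}W_jG^{1/2}$ converges in norm along this subsequence, and the limit is admissible.

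By Lemma \ref{lem:dual} again, there is a minimizer $W_*$ with $\kappa_1(W_*)=1$. Proposition \ref{prop:struct} gives $W_*=U^{-1/2}(PU)U^{-1/2}$ with $U$ as in Theorem \ref{th:matrix}. By that theorem and H\"older's inequality,
\[ NK_0^{-3}\leq\int\Tr W_*^{3/2}\leq\big(N|\Sp^6|\big)^{1-\frac3{2r}}\Big(\int\Tr\tilde W^r\Big)^{\frac3{2r}} . \]
Letting $r\to3/2$ we get $NK_0^{-3}\leq\int\Tr\tilde W^{3/2}$. We apply this to $\tilde W=W^{(j)}/\kappa_N(W^{(j)})$, where $W^{(j)}:=\min(W,j)$. Since $\kappa_N(W^{(j)})\to\kappa_N(W)\geq1$ as $j\to\infty$, we obtain \eqref{eq:main}.

Assume now that equality holds in \eqref{eq:main}, and take $r=3/2$, $q=6$. Let $v$ and $W'$ be given by Lemma \ref{lem:dual}. By \eqref{eq:main}, $W'$ is a minimizer and equality holds in \eqref{eq:dual}. Thus $W=(vv^T)^2$ and $Pv=vW'$. By Proposition \ref{prop:struct}, $W'=U^4$ with $PU=U^5$, and the rows of $v$ are combinations of the columns of $U$. In other words $v=OU$ for a constant $m\times N$ matrix $O$. From $v^Tv=U^2$ we get $O^TO=\Id$, and hence $W=OW'O^T$.

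Moreover $U$ realizes equality in \eqref{eq:matrix}, so that
\[ W'=U^{-1}PU=C^{-1}\diag(Pu_1/u_1,\dots,Pu_N/u_N)\,C . \]
Each $Pu_i/u_i$ corresponds to a bubble potential on $\R^6$. The symmetric matrices $W'(\xi)$ commute with each other, so they are diagonal in a fixed orthonormal basis, with these same entries. Thus $W$ has the stated form. Conversely, a direct sum of $N$ bubble potentials and of zeros has $\Num(W)\geq N$ and $\int\Tr W^{3/2}=NK_0^{-3}$. Finally, $\Delta^2-(1+\epsilon)V_{z,t}$ has a negative eigenvalue for every $\epsilon>0$, so $K_0^3$ cannot be lowered in \eqref{eq:clr}. \qed

\subsection{Proof of Corollary \ref{cor:conf}}
If $h=V^{1/2}g_0$, then $\operatorname{Vol}(\Sp^6,h)=\int V^{3/2}$ and, by conformal covariance, $\lambda_N(h)=1/\kappa_N(V)$. The same formulas define these quantities for generalized metrics. Since $\kappa_N$ is continuous on $L^{3/2}$,
\[ \Lambda_N(\Sp^6)=\inf\big\{\|V\|_{L^{3/2}}/\kappa_N(V):\ 0\leq V\in L^{3/2},\ V\neq0\big\}. \]
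Theorem \ref{th:main}, applied to $V/\kappa_N(V)$, shows that the quotient is at least $N^{2/3}K_0^{-2}$. Equality forces $V/\kappa_N(V)$ to be a single bubble potential, and hence $N=1$.

For the upper bound, let $\epsilon>0$. Choose $u_1,\dots,u_N\in C_c^\infty(\R^6)$ with disjoint supports, $\|u_i\|_{L^6}=1$ and $\|\Delta u_i\|_{L^2}^2\leq K_0^{-2}+\epsilon$. Then $V:=\sum_iu_i^4$ satisfies $\|V\|_{L^{3/2}}=N^{2/3}$ and $1/\kappa_N(V)\leq K_0^{-2}+\epsilon$. \qed

\begin{remark}\label{rem:dim}
The example of \cite{GGM78} adapts to the fourth order. On $\Sp^n$, the second distinct eigenvalue of the Paneitz operator is $\frac{n+4}{n-4}$ times the first and has multiplicity $n+1$. A constant potential $V$ slightly above it has $n+2$ bound states, while $K_0^{n/2}\int V^{n/4}$ is close to $\big(\frac{n+4}{n-4}\big)^{n/4}$. This number decreases with $n$ and equals $9$ for $n=8$. So for $k=2$ and $n\geq8$, \eqref{eq:clr} fails with $L=K_0^{n/2}$.
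\end{remark}

\appendix
\section{Technical results}

\subsection{Proof of Lemma \ref{lem:diff}}\label{app:diff}
Let $\ad_\mu X:=\frac12[p_\mu,X]$, $\pp^2:=\pp_\mu\pp_\mu$ and $\ad^2:=\ad_\mu\ad_\mu$. Left and right multiplication by $p_\mu$ are $\pp_\mu+\ad_\mu$ and $\pp_\mu-\ad_\mu$. Hence, if $X_{\mu\nu}=X_{\nu\mu}$,
\begin{equation}\label{eq:jordan}
(p_\mu\circ p_\nu)\circ X_{\mu\nu}=(\pp_\mu\pp_\nu+\ad_\mu\ad_\nu)X_{\mu\nu},\qquad p^2\circ X=(\pp^2+\ad^2)X .
\end{equation}
We also use that $D_\mu$ and all commutators $[X,\cdot\,]$ are derivations of the product $\circ$, and that
\begin{equation}\label{eq:Dp}
D_\mu p_\nu=A_{\mu\nu}-p_\mu\circ p_\nu+\tfrac12p^2\delta_{\mu\nu},\qquad D_\mu p_\mu=J+2p^2 .
\end{equation}

\textbf{The symmetry and \eqref{eq:divA}.} Since $Y_\rho=4\ad^2p_\rho$, \eqref{eq:Dp} and \eqref{eq:jordan} give
\begin{equation}\label{eq:Dp2}
(D_\rho+\pp_\rho)p^2=2\pp_\alpha A_{\alpha\rho}-2\pp^2p_\rho+2p^2\circ p_\rho=2\pp_\alpha A_{\alpha\rho}+\tfrac12Y_\rho .
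\end{equation}
By \eqref{eq:hess} and \eqref{eq:prod}, it follows that
\[ (D_\rho+\pp_\rho)A_{\mu\nu}=S\,\partial_\rho\partial_\mu\partial_\nu(U^{-1})\,S-\delta_{\mu\nu}\big(\pp_\alpha A_{\alpha\rho}+\tfrac14Y_\rho\big). \]
To obtain $\nabla_\rho A_{\mu\nu}$ we must add
\[ \pp_\rho A_{\mu\nu}+\pp_\mu A_{\rho\nu}+\pp_\nu A_{\mu\rho}-\delta_{\rho\mu}\pp_\alpha A_{\alpha\nu}-\delta_{\rho\nu}\pp_\alpha A_{\alpha\mu}. \]
So $\nabla_\rho A_{\mu\nu}+\frac14\delta_{\mu\nu}Y_\rho$ is symmetric. Equating its two contractions gives \eqref{eq:divA}.

\textbf{Proof of \eqref{eq:dF}.} We have $D_\rho F_{\mu\nu}=[p_\mu,D_\rho p_\nu]-[p_\nu,D_\rho p_\mu]$, and by \eqref{eq:Dp}
\[ [p_\mu,D_\rho p_\nu]=[p_\mu,A_{\nu\rho}]-\pp_\rho F_{\mu\nu}-\pp_\nu F_{\mu\rho}+\delta_{\nu\rho}\pp_\alpha F_{\mu\alpha}. \]
After antisymmetrization in $\mu,\nu$, the terms containing $\pp$ cancel those of \eqref{eq:nabla}.

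\textbf{Proof of \eqref{eq:comm}.} Write $X'_\nu:=[p_\alpha,X_{\alpha\nu}]$. By \eqref{eq:Dp},
\[ [D_\rho p_\alpha,X_{\alpha\nu}]=[A_{\rho\alpha},X_{\alpha\nu}]-\pp_\rho X'_\nu-\pp_\alpha[p_\rho,X_{\alpha\nu}]+\pp_\alpha[p_\alpha,X_{\rho\nu}]. \]
By \eqref{eq:nabla} and the rule $[p_\alpha,\pp_\beta X]=\pp_\beta[p_\alpha,X]+F_{\alpha\beta}\circ X$,
\begin{align*}
[p_\alpha,D_\rho X_{\alpha\nu}]={}&[p_\alpha,\nabla_\rho X_{\alpha\nu}]-2\big(\pp_\rho X'_\nu+F_{\alpha\rho}\circ X_{\alpha\nu}\big)-\pp_\alpha[p_\alpha,X_{\rho\nu}]\\
&-\big(\pp_\nu X'_\rho+F_{\alpha\nu}\circ X_{\alpha\rho}\big)+\big(\pp_\beta[p_\rho,X_{\beta\nu}]+F_{\rho\beta}\circ X_{\beta\nu}\big)\\
&+\delta_{\rho\nu}\big(\pp_\beta X'_\beta+F_{\alpha\beta}\circ X_{\alpha\beta}\big).
\end{align*}
The sum of these two expressions is $D_\rho X'_\nu$. Adding $3\pp_\rho X'_\nu+\pp_\nu X'_\rho-\delta_{\rho\nu}\pp_\beta X'_\beta$ gives \eqref{eq:comm}.

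\textbf{Proof of \eqref{eq:Q}.} Let $L_\mu:=D_\mu-\pp_\mu$. By \eqref{eq:prod}, $Q=L_\rho L_\rho L_\nu L_\nu\Id$, and $L_\nu L_\nu\Id=-J-p^2$. With \eqref{eq:Dp2} we find
\begin{equation}\label{eq:Q0}
Q=-L_\rho L_\rho J-2L_\rho(\pp_\alpha A_{\alpha\rho})-\tfrac12L_\rho Y_\rho+2L_\rho(\pp_\rho p^2).
\end{equation}
By \eqref{eq:nabla} and \eqref{eq:divA},
\begin{align*}
\nabla_\mu\nabla_\mu J&=(D_\mu-2\pp_\mu)(D_\mu+2\pp_\mu)J=D_\mu D_\mu J+2J^2+4\ad^2J,\\
D_\rho A_{\alpha\rho}&=D_\alpha J+\pp_\alpha J+4\pp_\rho A_{\alpha\rho}+\tfrac54Y_\alpha .
\end{align*}
Write $\pp\pp A:=\pp_\mu\pp_\nu A_{\mu\nu}$ and $\ad\ad A:=\ad_\mu\ad_\nu A_{\mu\nu}$. Using these two identities and \eqref{eq:jordan}--\eqref{eq:Dp2}, the four terms of \eqref{eq:Q0} are
\begin{align*}
L_\rho L_\rho J&=\nabla_\mu\nabla_\mu J-3J^2-6\ad^2J-2\pp_\mu D_\mu J-\pp^2J,\\
L_\rho(\pp_\alpha A_{\alpha\rho})&=A_{\mu\nu}A_{\nu\mu}+\pp_\mu D_\mu J+2\pp\pp A-\ad\ad A+\tfrac32\pp^2J+\tfrac12\ad^2J+\tfrac54\pp_\mu Y_\mu,\\
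L_\rho Y_\rho&=\nabla_\mu Y_\mu+\pp_\mu Y_\mu,\\
L_\rho(\pp_\rho p^2)&=\pp^2J+\ad^2J+2\ad^2p^2+2\pp\pp A+\tfrac12\pp_\mu Y_\mu .
\end{align*}
Therefore
\[ Q=-\nabla_\mu\nabla_\mu J-\tfrac12\nabla_\mu Y_\mu+3J^2-2A_{\mu\nu}A_{\nu\mu}+7\ad^2J+2\ad\ad A+4\ad^2p^2-2\pp_\mu Y_\mu . \]
Now $4\ad^2p^2=[p_\alpha,2\pp_\mu F_{\alpha\mu}]=2\pp_\mu Y_\mu-2F_{\mu\nu}F_{\nu\mu}$. Moreover, contracting \eqref{eq:comm} for $X=F$ and using \eqref{eq:dF},
\[ \nabla_\mu Y_\mu=4\ad^2J-4\ad\ad A-2F_{\mu\nu}F_{\nu\mu}. \]
We use these relations to eliminate $\ad^2p^2$ and $\ad\ad A$. Since $4\ad^2J=[p_\mu,Z_\mu]$, the result is \eqref{eq:Q}. \qed

\subsection{A Clifford algebra computation}

\begin{lemma}\label{lem:cliff}
The form \eqref{eq:curv} satisfies $(\tau\otimes\Tr)(2\mathcal F)^3=\frac{10}3\mathcal G\,dx$.
\end{lemma}

\begin{proof}
Write $e^{\mu\nu}:=dx^\mu\wedge dx^\nu$. For a symmetric real $6\times6$ matrix $a$ and an antisymmetric one $f$, set
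\[ \Theta(a+f):=\big(\gamma_{\mu\alpha}a_{\nu\alpha}-\tfrac12f_{\mu\nu}-\tfrac14\gamma_{\mu\nu\alpha\beta}f_{\alpha\beta}\big)e^{\mu\nu}, \]
and define a trilinear form $b$ by $\tau\big(\Theta(s)\Theta(s')\Theta(s'')\big)=b(s,s',s'')\,dx$. It is invariant under cyclic permutations and under $O(6)$. By Weyl's theorem on orthogonal invariants it is a combination of products of traces. In particular its restriction to symmetric matrices is a symmetric form, and there are constants $c_1,\dots,c_4$ with
\begin{gather*}
b(a,f,f')=c_1\tr a\,\tr(ff')+c_2\tr(aff'),\\
b(f,a,a')=c_3\tr(faa'),\qquad b(f,f',f'')=c_4\tr(ff'f'').
\end{gather*}

We evaluate $b$ on special matrices; Latin indices are not summed. For $i\neq j$ let $\eta_{ij}:=\gamma_{ij}e^{ij}=\eta_{ji}$. These elements commute. A product of three of them equals $\gamma_1\cdots\gamma_6\,dx$ if all six indices are distinct, and is zero otherwise. Let $\epsilon_{ij}$ be the matrix units, $f^{ij}:=\epsilon_{ij}-\epsilon_{ji}$, and let $\Pi_{ij}$ be the sum of the six elements $\eta_{kl}$ with $k<l$ and $k,l\notin\{i,j\}$. For $a=\diag(a_1,\dots,a_6)$ we have
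\[ \Theta(a)=\sum_{i<j}(a_i+a_j)\eta_{ij},\qquad\Theta(f^{ij})=-e^{ij}-\gamma_{ij}\Pi_{ij},\qquad\Pi_{12}^2=6\eta_{34}\eta_{56}. \]

Summing over the perfect matchings of $\{1,\dots,6\}$ gives
\[ b(a,a,a)=36\sum_{i<j<l}a_ia_ja_l=6(\tr a)^3-18\tr a\,\tr a^2+12\tr a^3 . \]

Next, $\Theta(f^{12})^2=2\eta_{12}\Pi_{12}-\Pi_{12}^2$, so $b(a,f^{12},f^{12})=6\tr a-12(a_1+a_2)$. Thus $c_1=-3$ and $c_2=12$.

For $a=\epsilon_{11}$ and $a'=\epsilon_{12}+\epsilon_{21}$ we have $\Theta(a')=\sum_{j\geq3}(\gamma_{2j}e^{1j}+\gamma_{1j}e^{2j})$, and $\Theta(a)\Theta(a')=2e^{12}\Pi_{12}$. Hence $b(f^{12},a,a')=-12$. As $\tr(f^{12}aa')=-1$, we get $c_3=12$.

Finally, the only non-zero terms in $\Theta(f^{12})\Theta(f^{23})\Theta(f^{31})$ are the six products
\[ -\gamma_{12}\eta_{3i}\,\gamma_{23}\eta_{1j}\,\gamma_{31}\eta_{2l}=\gamma_{12}\gamma_{23}\gamma_{31}\,\eta_{3i}\eta_{1j}\eta_{2l}=\gamma_1\cdots\gamma_6\,dx \]
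with $\{i,j,l\}=\{4,5,6\}$. As $\tr(f^{12}f^{23}f^{31})=1$, we get $c_4=6$.

Writing $A$ and $F$ as sums of tensor products, we conclude that $(\tau\otimes\Tr)(2\mathcal F)^3$ is $dx$ times
\[ 6\Tr J^3+\TR\big(-18JA^2+12A^3+36A^2F-9JF^2+36AF^2+6F^3\big). \]
With $A=E+\frac16J$ and \eqref{eq:JEF}, this equals
\[ \tfrac{10}3\Tr J^3+\TR\big(-12JE^2-3JF^2+12E^3+36E^2F+36EF^2+6F^3\big)=\tfrac{10}3\mathcal G .\qedhere \]
\end{proof}

\end{document}
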